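\documentclass[12pt,leqno,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{remark}[para]{Remark}
\newtheorem{notation}[para]{Notation}
\newtheorem{definition}[para]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\numberwithin{equation}{para}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\HH{{\mathbb H}}
\newcommand\FF{{\mathbb F}_2}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Minimal growth rates for surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exponential growth rate of the fundamental group of a closed
hyperbolic surface is minimized by its standard generating set. In
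the orientable case of genus $2$ the minimum is $6.9798\ldots$. Apart
from the addition of inverses and of the identity, the only generating
sets that attain the minimum are those obtained by cutting the surface
open into a polygon along loops at a single point.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group and let $X$ be a finite generating set. For
$\gamma\in\Gamma$ we denote by $|\gamma|_X$ the length of a shortest
word in $X\cup X^{-1}$ that represents $\gamma$. The {\it growth rate}
of $X$ is
$$\omega(X)=\lim_{m\to\infty}
\#\{\gamma\in\Gamma\;|\;|\gamma|_X\le m\}^{1/m},$$
and the {\it minimal growth rate} $\omega(\Gamma)$ is the infimum of
$\omega(X)$ over all finite generating sets.

The number $\omega(\Gamma)$ constrains every geometry that $\Gamma$ can
carry. In an isometric action whose orbits grow slowly, each generating
set must contain an element that moves the base point far. This is the
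way growth rates are used in \cite{SW} and in \cite[Section 5]{CS}.
Exact values are scarce. A free group of rank $r$ has minimal growth
rate $2r-1$, and certain free and amalgamated products have been treated
by Mann \cite{Mann} and by Bucher and Talambutsa \cite{BT}. Fujiwara and
Sela \cite{FS} have shown that the infimum is attained for every
non-elementary hyperbolic group, but their proof does not identify it.

A long-standing problem is to determine $\omega(\Gamma)$ when $\Gamma$
is the fundamental group of a closed orientable surface of genus
$g\ge2$, and in particular to decide whether the standard generators
are optimal; see \cite{GH} and \cite[Chapter VII]{Harpe}. The growth
rate of the standard generators was computed by Cannon (see \cite{CW}),
and is slightly less than $4g-1$. The best earlier lower bound that we
know of is $4g-3$, which comes from a free subgroup of rank $2g-1$
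\cite[Chapter VII]{Harpe}. Thus in genus $2$ the minimum was known to
lie between $5$ and $6.9798\ldots$. We shall solve the problem for all
closed hyperbolic surfaces, orientable or not.

Throughout the paper $S$ is a closed connected surface with $\chi(S)<0$,
and
$$\Gamma=\pi_1(S),\qquad r=2-\chi(S)\ge3.$$
In the orientable case $r=2g$. We call a generating set $X$ {\it
geometric} if it has $r$ elements and $\Gamma$ has a presentation
$\langle X\,|\,w\rangle$ in which each generator occurs exactly twice in
$w$, with exponents $\pm1$. These are the generating sets that arise
when $S$ is built by gluing the sides of a $2r$-gon in pairs. The
standard generating set is one of them. We denote by $\lambda_r$ the
largest real root of
$$P_r(t)=t^r-(2r-2)(t^{r-1}+\cdots+t)+1.$$
For example, $\lambda_3=(5+\sqrt{21})/2$ and $\lambda_4=6.9798\ldots$.

\begin{theorem}\label{main}
Every finite generating set $X$ of $\Gamma$ satisfies
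$\omega(X)\ge\lambda_r$. Equality holds if and only if
$X\cup X^{-1}\cup\{1\}=X_0\cup X_0^{-1}\cup\{1\}$ for some geometric
generating set $X_0$. In particular, $\omega(\Gamma)=\lambda_r$.
\end{theorem}

\begin{remark}
The proof also shows that the least edge-isoperimetric constant of a
Cayley graph of $\Gamma$ is $2\sqrt{r(r-2)}$ (Corollary \ref{cheeger}).
The lower bound supplied by the first $\ell^2$-Betti number \cite{LPV}
is $2(r-2)$.
\end{remark}

Parts of our method resemble the one that Culler and Shalen used in
\cite{CS} to estimate Margulis numbers. In their earlier paper
\cite{paradoxical}, a paradoxical decomposition of a free group is
weighed with a Patterson--Sullivan measure to produce a numerical
inequality. The idea of \cite{CS} is that the group need not be free.
Elliptic elements of an action on a tree give a decomposition that can
be weighed in the same way. We shall apply such decompositions, not to
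the generators themselves, but to auxiliary elements that are read off
from the relation among them. The role of the measure is played by the
weights $t^{|\gamma|_X}$ of the Poincar\'e series.

The essential case is that of a non-geometric generating set $X$ with
$r$ elements. By theorems of Zieschang \cite{Z} and Louder \cite{Louder}
there is then a single defining relator $w$, but it may be arbitrarily
long and may overlap itself heavily. We show that, whatever $w$ may be,
any $n$ linearly independent cycles in the Cayley graph use at least
$(2r-1)n$ edges in all.

To see where this number comes from, take $r=4$ and
$w=[ac,b][c,d]$, and suppose that the cycles are $n$ translates of the
loop defined by $w$. The letter $a$ occurs twice in $w$, so the loops
are strung together in chains along their $a$-edges. The chains run
along cosets of a cyclic subgroup, and the number of $a$-edges is at
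least $n$ plus the number of these cosets that occur. The same holds for
$b$ and $d$. The three cyclic subgroups generate their free product, and
the associated decomposition shows that at least $2n$ cosets occur in
total. This accounts for $5n$ edges. The letter $c$ occurs four times,
and gives rise to two non-commuting cyclic subgroups by itself. A second
decomposition shows that it accounts for another $2n$ edges.

Now choose a spanning tree consisting of geodesics from the identity.
Each edge outside the tree closes up a cycle, and by the marriage
theorem these cycles can be given $2r-1$ edges apiece, with no edge
given twice. Each cycle has at most two edges at any given distance from
the identity, so some of its share lies far back, where the weights are
large. Thus the edges outside the tree carry very little weight, and the
growth rate exceeds $\lambda_r$.

Two further ingredients have a history. The use of leading terms in
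group rings goes back to Higman \cite{Higman}; Newton polytopes of
relators appear in \cite{FT}, and orderings were used to count relator
cycles in \cite{HW} and \cite{LW}. The passage from an isoperimetric
inequality to a paradoxical decomposition by way of the marriage theorem
is classical; see \cite{CGH}.

Section \ref{subgroup section} collects the facts about $\Gamma$ that we
need. The decompositions are constructed in Section
\ref{decomposition section} and applied to group rings in Section
\ref{support section}. The bound on cycles is proved in Section
\ref{cycle section}, and is converted into a bound on growth in Section
\ref{growth section}. Section \ref{reflection section} deals with
generating sets that contain a geometric one. The theorem and two
corollaries are proved in Section \ref{final section}.

\section{Subgroups and generating sets}\label{subgroup section}

\begin{definition}
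Elements $c_1,\ldots,c_k$ of $\Gamma$ are {\it independent} if they form
a basis of a free subgroup.
\end{definition}

\begin{para}\label{subgroups}
The vector space $H_1(\Gamma;\FF)$ has dimension $r$. A subgroup of
infinite index in $\Gamma$ is free. A subgroup of finite index $d$ is
the group of a closed surface, and its first homology over $\FF$ has
dimension $2+d(r-2)$.

In particular every $2$-generator subgroup is free. Hence two elements
of $\Gamma$ are independent unless they lie in a cyclic subgroup.
Furthermore, every non-cyclic finitely generated subgroup $K$ satisfies
$\dim H_1(K;\RR)\ge2$, and every non-trivial finitely generated subgroup
maps onto $\ZZ$. By \cite{Higman}, the last property implies that the
group ring $\FF\Gamma$ has no zero divisors.
\end{para}

\begin{lemma}\label{free or all}
Suppose that the classes of $c_1,\ldots,c_k$ in $H_1(\Gamma;\FF)$ are
linearly independent. Then either $c_1,\ldots,c_k$ are independent, or
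$k=r$ and they generate $\Gamma$.
\end{lemma}

\begin{proof}
Let $K$ be the subgroup that they generate. Then
$\dim H_1(K;\FF)=k\le r$. If $K$ has finite index $d$, then
$2+d(r-2)=k$, so that $d=1$ and $k=r$. Otherwise $K$ is free of rank
$k$, and any $k$ elements that generate it form a basis.
\end{proof}

The next result is due to Zieschang \cite{Z} for orientable surfaces of
genus other than $3$. For the remaining surfaces we rely on Louder
\cite{Louder}, who treats the general case.

\begin{theorem}[Zieschang, Louder]\label{nielsen}
Every generating $r$-tuple of $\Gamma$ is Nielsen equivalent to the
standard one.
\end{theorem}

\begin{para}\label{cayley}
The {\it Cayley graph} of a generating set $X$ has vertex set $\Gamma$,
and has an edge $(\gamma,x)$ from $\gamma$ to $\gamma x$ for each
$\gamma\in\Gamma$ and each $x\in X$. We call $(\gamma,x)$ an {\it
$x$-edge}. The group $\Gamma$ acts freely on this graph on the left.

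If $X$ has $r$ elements, Theorem \ref{nielsen} gives a presentation
$\Gamma=\langle X\,|\,w\rangle$, where $w$ is a cyclically reduced word
which is the image of the standard relator under an isomorphism of free
groups. The $2$-complex of this presentation is therefore homotopy
equivalent to $S$. By a theorem of Weinbaum \cite{Weinbaum}, no
non-empty proper subword of a cyclically reduced relator is trivial in
the one-relator group that it defines. Hence $w$ traces out a simple
loop in the Cayley graph.
\end{para}

\section{Decompositions}\label{decomposition section}

A free product of cyclic groups acts on a tree, in such a way that the
generators of the factors are elliptic and have distinct fixed vertices.
The following lemma is the form that the decomposition of
\cite[Proposition 6.1]{CS} takes for this action, with multiplication
written on the right.

\begin{lemma}\label{decomposition}
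If $c_1,\ldots,c_k$ are independent, there are pairwise disjoint subsets
$D_1,\ldots,D_k$ of $\Gamma$ such that
$(\Gamma-D_i)\,c_i^{\,j}\subset D_i$ for every $i$ and every integer
$j\ne0$.
\end{lemma}

\begin{proof}
Set $K=\langle c_1,\ldots,c_k\rangle$, and choose a representative of
each left coset of $K$. Every element of $\Gamma$ is uniquely a product
$\tau\kappa$, where $\tau$ is a representative and $\kappa\in K$. Let
$D_i$ consist of the elements for which the reduced word representing
$\kappa$ ends in $c_i^{\pm1}$. These sets have the required properties.
\end{proof}

\begin{notation}
For a finite set $A\subset\Gamma$ and an element $c\in\Gamma$, we denote
by $m(A,c)$ the number of left cosets $\gamma\langle c\rangle$ that meet
$A$.
\end{notation}

\begin{proposition}\label{cosets}
If $c_1,\ldots,c_k$ are independent, then every finite set
$A\subset\Gamma$ satisfies
$$\sum_{i=1}^k m(A,c_i)\ge(k-1)|A|.$$
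\end{proposition}

\begin{proof}
By Lemma \ref{decomposition}, distinct elements of $\Gamma-D_i$ lie in
distinct left cosets of $\langle c_i\rangle$. Hence
$m(A,c_i)\ge|A|-|A\cap D_i|$. Since the $D_i$ are disjoint, summing over
$i$ gives the result.
\end{proof}

\section{Supports in the group ring}\label{support section}

\begin{notation}
We set $R=\FF\Gamma$. For $0\ne f\in R$, we denote by $K(f)$ the
subgroup generated by the elements $a^{-1}b$ with $a,b\in\supp f$. For a
finite set $A\subset\Gamma$ we define a vector space
$$L(f,A)=\{h\in Rf\;|\;\supp h\subset A\}.$$
\end{notation}

\begin{para}\label{normalize}
Neither $K(f)$ nor $L(f,A)$ changes when $f$ is multiplied on the left
by an element of $\Gamma$. We may therefore normalize $f$ so that
$1\in\supp f$. The group $K=K(f)$ is then generated by $\supp f$. Right
multiplication by $f$ preserves the span of each left coset of $K$, and
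hence
\begin{equation}\label{direct sum}
L(f,A)=\bigoplus_{\gamma K}L(f,A\cap\gamma K).
\end{equation}
The summand indexed by $\gamma K$ is contained in $\gamma(\FF K)f$.
\end{para}

\begin{lemma}\label{cyclic support}
If $K(f)$ is an infinite cyclic group $\langle c\rangle$, then
$\dim L(f,A)\le|A|-m(A,c)$ for every finite set $A\subset\Gamma$.
\end{lemma}

\begin{proof}
After normalization, $f$ is a Laurent polynomial in $c$ with at least
two terms, and so it divides no monomial. Hence $L(f,A\cap\gamma K)$
contains no element of $\Gamma$. If $\gamma K$ meets $A$, this space
therefore has dimension at most $|A\cap\gamma K|-1$. The assertion
follows from (\ref{direct sum}).
\end{proof}

\begin{proposition}\label{noncyclic support}
If $K(f)$ is not cyclic, then $\dim L(f,A)\le|A|/2$ for every finite set
$A\subset\Gamma$.
\end{proposition}

\begin{proof}
We use induction on $|\supp f|$. Normalize $f$ as in \ref{normalize} and
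set $K=K(f)$. By (\ref{direct sum}), after a left translation we may
assume that $A\subset K$.

Let $\Pi$ be the convex hull of the image of $\supp f$ in $H_1(K;\RR)$.
Since $\supp f$ contains $1$ and generates $K$, the polytope $\Pi$ has
the same dimension as $H_1(K;\RR)$, which is at least $2$ by
\ref{subgroups}. Choose two edges $\Pi_1$ and $\Pi_2$ of $\Pi$ that are
not parallel. For $i=1,2$, choose a homomorphism $\phi_i:K\to\RR$ whose
maximum on $\Pi$ is attained exactly on $\Pi_i$.

For $0\ne h\in\FF K$, let $T_i(h)$ be the sum of those elements of
$\supp h$ at which $\phi_i$ is largest, and set $f_i=T_i(f)$. There are
no zero divisors, so $T_i(uf)=T_i(u)f_i$ whenever $0\ne u\in\FF K$.
Thus $T_i$ sends the non-zero elements of $L(f,A)$ into $L(f_i,A)$.
Filter $L(f,A)$ by the largest value of $\phi_i$ on the support. Then
$T_i$ induces an injective linear map on each successive quotient, and
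the images of these maps are supported on distinct level sets of
$\phi_i$. It follows that
\begin{equation}\label{degenerate}
\dim L(f,A)\le\dim L(f_i,A)\qquad\text{for }i=1,2.
\end{equation}

Each $f_i$ has fewer terms than $f$. If one of the groups $K(f_i)$ is
not cyclic, the conclusion follows from (\ref{degenerate}) and the
induction hypothesis. Otherwise we may write
$K(f_i)=\langle c_i\rangle$. Both endpoints of $\Pi_i$ lie in the image
of $\supp f_i$, so the class of $c_i$ in $H_1(K;\RR)$ is non-zero and
parallel to $\Pi_i$. The subgroup $\langle c_1,c_2\rangle$ of $K$ is
therefore not cyclic, and by \ref{subgroups} the elements $c_1$ and
$c_2$ are independent. Combining (\ref{degenerate}) with Lemma
\ref{cyclic support} and Proposition \ref{cosets}, we obtain
$$2\dim L(f,A)\le2|A|-m(A,c_1)-m(A,c_2)\le|A|.$$
This completes the induction.
\end{proof}

\section{Relators and cycles}\label{cycle section}

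In this section $X$ is a generating set with $r$ elements, $Y$ is its
Cayley graph, and $w$ is a relator as in \ref{cayley}. The classes of
the elements of $X$ form a basis of $H_1(\Gamma;\FF)$. Chains in graphs
will have coefficients in $\FF$.

\begin{para}\label{fox}
The $1$-chains of $Y$ form a free left $R$-module with basis
$e_x=(1,x)$, $x\in X$. Let $\zeta$ be the simple loop that starts at $1$
and reads $w$. As a chain,
$$\zeta=\sum_{x\in X}f_x\,e_x,$$
where $f_x$ is the image in $R$ of the Fox derivative
$\partial w/\partial x$. Since $\zeta$ is simple, $|\supp f_x|$ is the
number of occurrences of $x^{\pm1}$ in $w$. Attaching disks along the
translates of $\zeta$ makes $Y$ simply connected, so the space of
$1$-cycles of $Y$ is $R\zeta$.

Let $\varepsilon:\ZZ\Gamma\to\ZZ$ be the ring homomorphism that extends
the orientation character of $S$. By Poincar\'e duality,
$H^2(\Gamma;\ZZ\Gamma)$ is infinite cyclic, and $\Gamma$ acts on it
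through $\varepsilon$. Computing this module from the presentation
complex, we find that
\begin{equation}\label{ideal}
\sum_{x\in X}\frac{\partial w}{\partial x}\,\ZZ\Gamma=\ker\varepsilon.
\end{equation}
Reduction modulo $2$ shows that the $f_x$ generate the augmentation
ideal $I$ of $R$ as a right ideal.

Let $\theta:R\to H_1(\Gamma;\FF)$ be the linear map that sends each
group element to its homology class. It maps $I$ onto
$H_1(\Gamma;\FF)$, and $\theta(f\gamma)=\theta(f)$ for all $f\in I$ and
$\gamma\in\Gamma$. Hence the $r$ classes $\theta(f_x)$ span
$H_1(\Gamma;\FF)$, and so they form a basis. In particular each $f_x$ is
a non-zero element of $I$, and $|\supp f_x|$ is positive and even.
\end{para}

\begin{definition}\label{thin}
We say that $x\in X$ is {\it thin} if $K(f_x)$ is cyclic. In this case
we choose $\gamma_x\in\supp f_x$ and a generator $c_x$ of
$\gamma_xK(f_x)\gamma_x^{-1}$, so that
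$$f_x=p_x(c_x)\,\gamma_x$$
for a non-zero Laurent polynomial $p_x$.
\end{definition}

\begin{lemma}\label{thin independent}
If $X'$ is a proper subset of $X$ consisting of thin generators, then
the elements $c_x$ with $x\in X'$ are independent.
\end{lemma}

\begin{proof}
The class $\theta(f_x)=\theta(p_x(c_x))$ is a non-zero multiple of
$\theta(c_x)$. By \ref{fox}, the classes of the $c_x$ are therefore
linearly independent. Since $|X'|<r$, Lemma \ref{free or all} applies.
\end{proof}

\begin{proposition}\label{all thin}
If every element of $X$ is thin, then $X$ is geometric.
\end{proposition}

\begin{proof}
Fix $x\in X$, and let $m$ be the number of occurrences of $x^{\pm1}$ in
$w$. By \ref{fox}, $m$ is positive and even. We must show that $m\le2$.

Set $C=\langle c_x\rangle$, and consider the projection of $\zeta$ to
$C\backslash Y$. Since $\supp f_x\subset C\gamma_x$, all the $x$-edges
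of $\zeta$ project to a single edge, whose endpoints we call $p$ and
$q$. For $y\ne x$ we have
$\supp f_y\subset\langle c_y\rangle\gamma_y$, and
$C\cap\langle c_y\rangle=\{1\}$ by Lemma \ref{thin independent}, since
$r\ge3$. Hence the remaining edges of $\zeta$ have distinct projections.

Let $Y'$ be obtained from $Y$ by deleting the open $x$-edges. The
elements of $X-\{x\}$ are independent by Lemma \ref{free or all}, so
$Y'$ is a forest. Each component of $C\backslash Y'$ therefore has
cyclic fundamental group, and its space of cycles has dimension at most
$1$.

Deleting the open $x$-edges from $\zeta$ leaves $m$ arcs, some of which
may be single points. Those which are not points project to non-zero
chains with disjoint supports, and these chains are consequently
linearly independent. They belong to the space $Z$ of chains that are
supported in the components of $C\backslash Y'$ containing $p$ or $q$
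and have boundary $0$ or $p+q$.

Suppose first that $p\ne q$. If $p$ and $q$ lie in the same component,
the cycles in $Z$ form a subspace of dimension at most $1$ and of
codimension $1$. If they lie in different components, every element of
$Z$ is a cycle. In either case $\dim Z\le2$. None of the arcs is a
point, for otherwise the cyclic word $w$ would contain $x^{\pm2}$, and
this would force $p=q$. Hence $m\le2$.

Now suppose that $p=q$. Then $\dim Z\le1$, so all but at most one of the
arcs are points. After replacing $w$ by a cyclic permutation of
$w^{\pm1}$, which does not affect (\ref{ideal}), we have $w=x^mz$, where
$z$ does not involve $x$. Assume that $m>2$, and choose
$\xi\in\CC-\{\pm1\}$ with $\xi^m=1$. Since $m$ is even we have
$\varepsilon(x^m)=\varepsilon(z)=1$. There is therefore a ring
homomorphism $\psi:\ZZ\Gamma\to\CC$ with $\psi(x)=\xi$ and
$\psi(y)=\varepsilon(y)$ for $y\in X-\{x\}$. It satisfies
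$$\psi\Big(\frac{\partial w}{\partial x}\Big)=1+\xi+\cdots+\xi^{m-1}=0,
\qquad
\psi\Big(\frac{\partial w}{\partial y}\Big)
=\psi\Big(x^m\frac{\partial z}{\partial y}\Big)
=\varepsilon\Big(\frac{\partial w}{\partial y}\Big)=0.$$
By (\ref{ideal}), $\psi$ vanishes on $x-\varepsilon(x)$. This is
impossible since $\xi\ne\pm1$.
\end{proof}

\begin{proposition}\label{isoperimetric}
Suppose that $X$ is not geometric. Then the union of the supports of any
$n$ linearly independent $1$-cycles of $Y$ contains at least $(2r-1)n$
edges.
\end{proposition}

\begin{proof}
By \ref{fox} the cycles have the form $u_1\zeta,\ldots,u_n\zeta$, where
$u_1,\ldots,u_n\in R$ are linearly independent. Set
$$B=\bigcup_{i=1}^n\supp u_i,\qquad
A_x=\bigcup_{i=1}^n\supp(u_if_x).$$
Then $|B|\ge n$, and the number of edges in question is
$\sum_{x\in X}|A_x|$. Since $R$ has no zero divisors, the elements
$u_if_x$ are linearly independent for each $x$. Thus
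$\dim L(f_x,A_x)\ge n$.

If $x$ is not thin, Proposition \ref{noncyclic support} gives
\begin{equation}\label{thick count}
|A_x|\ge2n.
\end{equation}

If $x$ is thin, Lemma \ref{cyclic support} gives
$$|A_x|\ge n+m(A_x,\gamma_x^{-1}c_x\gamma_x)
=n+m(A_x\gamma_x^{-1},c_x).$$
The set $A_x\gamma_x^{-1}$ is the union of the supports of the elements
$u_ip_x(c_x)$. Right multiplication by $p_x(c_x)$ maps the span of each
left coset of $\langle c_x\rangle$ injectively to itself, so
$A_x\gamma_x^{-1}$ meets the same cosets as $B$. Hence
\begin{equation}\label{thin count}
|A_x|\ge n+m(B,c_x).
\end{equation}

Let $k$ be the number of thin generators. By Proposition \ref{all thin}
we have $k<r$. If $k=0$, the conclusion follows from
(\ref{thick count}). If $k>0$, Lemma \ref{thin independent} and
Proposition \ref{cosets} show that the sum of $m(B,c_x)$ over the thin
generators is at least $(k-1)|B|\ge(k-1)n$. With (\ref{thick count}) and
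(\ref{thin count}), this yields
$$\sum_{x\in X}|A_x|\ge2(r-k)n+kn+(k-1)n=(2r-1)n,$$
as asserted.
\end{proof}

\section{Cycles and word growth}\label{growth section}

The {\it Poincar\'e series} of a finite generating set $X$ is
$V(t)=\sum_{\gamma\in\Gamma}t^{|\gamma|_X}$. Its radius of convergence
is $1/\omega(X)$.

\begin{proposition}\label{weighing}
Let $X$ be a generating set with $r$ elements which is not geometric.
Then for $0<t<1/\omega(X)$ we have
$$(2r-1)t-1<\frac{2r\,t^r}{1+2t+2t^2+\cdots+2t^{r-1}}.$$
\end{proposition}

\begin{proof}
Let $Y$ be the Cayley graph. Since $X$ gives a basis of
$H_1(\Gamma;\FF)$, some homomorphism $\Gamma\to\ZZ/2$ sends every
generator to $1$. Hence the endpoints of any edge $e$ have word lengths
$j-1$ and $j$ for some $j\ge1$. We call $j$ the {\it level} of $e$, and
$t^j$ its {\it weight}.

For each vertex $\gamma\ne1$, choose an edge joining it to a vertex of
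smaller word length. The chosen edges form a spanning tree, of total
weight $V(t)-1$. We call the other edges {\it redundant}. Let $E(t)$ be
the total weight of all the edges, and $N(t)$ that of the redundant
ones. Every vertex has valence $2r$, so that
$2rV(t)=(1+t^{-1})E(t)$. Therefore
\begin{equation}\label{euler}
E(t)=\frac{2rt}{1+t}V(t),\qquad
N(t)=E(t)-V(t)+1>\frac{(2r-1)t-1}{1+t}V(t).
\end{equation}

A redundant edge $e$, together with the arc of the tree that joins its
endpoints, forms a cycle $\zeta_e$. These cycles are linearly
independent, since $e$ is the only redundant edge of $\zeta_e$. If $e$
has level $j$, then $\zeta_e$ has no edge of level greater than $j$, and
has at most two edges of any given level.

By M. Hall's form of the marriage theorem \cite{Hall}, an indexed family
of finite sets has distinct representatives provided that any $k$ of the
sets contain at least $k$ elements in all. Proposition
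\ref{isoperimetric} shows that this condition holds for the family in
which the edge set of each $\zeta_e$ is listed $2r-1$ times. We obtain
pairwise disjoint sets $M_e$, indexed by the redundant edges, such that
$M_e$ consists of $2r-1$ edges of $\zeta_e$.

Let $e$ have level $j$. Since $t<1$, the weight of $M_e$ is at least
that of a set with two edges at each of the levels
$j,j-1,\ldots,j-r+2$ and one edge at level $j-r+1$. That is, it is at
least
$$t^j\cdot t^{1-r}(1+2t+\cdots+2t^{r-1}).$$
Summing over the redundant edges, we find that
$$N(t)\,t^{1-r}(1+2t+\cdots+2t^{r-1})\le E(t).$$
The conclusion follows on substituting (\ref{euler}) and dividing by
$V(t)/(1+t)$.
\end{proof}

\section{Some reflection groups}\label{reflection section}

\begin{para}\label{tessellation}
Let $X_0$ be a geometric generating set, with relator $w$ of length
$2r$. Gluing the sides of a $2r$-gon according to $w$ produces a closed
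surface $S'$ with some number $v$ of vertices, and the presentation
complex is obtained by identifying these vertices. Thus $\Gamma$ is the
free product of $\pi_1(S')$ and a free group of rank $v-1$. As $\Gamma$
is freely indecomposable and not cyclic, we have $v=1$. Taking the
polygon to be a regular hyperbolic one with angles $\pi/r$, we may
identify the Cayley graph $Y$ of $X_0$ with the $1$-skeleton of the
regular tessellation of $\HH^2$ by $2r$-gons, $2r$ of which meet at each
vertex.

The cells of the dual tessellation are again regular $2r$-gons with
angles $\pi/r$. The reflections in the sides of one of them generate a
Coxeter group $W$, whose Cayley graph is also $Y$. Both $\Gamma$ and $W$
have finite index in the symmetry group of the tessellation.

Steinberg's formula for the growth series of a Coxeter group
\cite[Chapter 17]{Davis} shows that the Poincar\'e series of $X_0$
satisfies
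$$\frac1{V(t)}=1-\frac{2rt}{1+t}
+\frac{2r\,t^r}{(1+t)(1+t+\cdots+t^{r-1})}
=\frac{P_r(t)}{(1+t)(1+t+\cdots+t^{r-1})}.$$
(Compare \cite{CW}.) The polynomial $P_r$ is reciprocal, has two sign
changes, and is negative at $1$. Its positive roots are therefore
$\lambda_r>1$ and $t_r=1/\lambda_r$. Since $V$ has non-negative
coefficients, its radius of convergence is its least positive pole
$t_r$. Hence $\omega(X_0)=\lambda_r$, the series $V(t_r)$ diverges, and
\begin{equation}\label{root}
(2r-1)t_r-1=\frac{2r\,t_r^{\,r}}{1+t_r+\cdots+t_r^{\,r-1}}.
\end{equation}
In particular $\lambda_r<2r-1$.
\end{para}

\begin{para}\label{junction}
We write $\ell$ for word length in $W$. A {\it first letter} or {\it
last letter} of $u\in W$ is a generator that begins or ends,
respectively, some reduced word for $u$. Two generators are {\it remote}
if the corresponding sides are disjoint, so that their product has
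infinite order. The last letters of $u$ generate a finite group
\cite[Section 4.7]{Davis}, and so are contained in a pair of adjacent
generators. The same is true of the first letters.

Suppose that every last letter of $u$ is remote from every first letter
of $u'$. Consider the words obtained by following a reduced word for $u$
with a reduced word for $u'$. None of them has two equal consecutive
letters, and no braid move can involve both letters at the junction.
This set of words is thus closed under braid moves. By Tits's solution
of the word problem \cite[Section 3.4]{Davis}, it is exactly the set of
reduced words for $uu'$.
\end{para}

\begin{proposition}\label{extra generator}
Let $X$ be a finite generating set which contains a geometric generating
set $X_0$ and an element $y\notin X_0\cup X_0^{-1}\cup\{1\}$. Then
$\omega(X)>\lambda_r$.
\end{proposition}

\begin{proof}
We keep the notation of \ref{tessellation}. Fix remote generators $a$
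and $b$ of $W$. Let $Q$ be the set of non-trivial elements whose only
first letter is $a$ and whose only last letter is $b$. By
\ref{junction}, $Q$ is a semigroup on which $\ell$ is additive.

Any $u\in W$ can be extended to an element $vuv'\in Q$, with
$\ell(vuv')=\ell(v)+\ell(u)+\ell(v')$ and $\ell(v),\ell(v')\le2r$.
Indeed, since $2r\ge6$, some generator is remote from all the last
letters of $u$, and it can be joined to $b$ by a sequence of distinct
generators in which consecutive terms are remote. We take $v'$ to be the
product of this sequence, construct $v$ in the same way on the left, and
apply \ref{junction} at each step.

In particular, a geodesic in $Y$ from $1$ to $y$, which has length at
least $2$, extends to a geodesic whose Coxeter labels spell an element
$q_0\in Q$. We now identify the vertex set of $Y$ with $W$ so that this
extended geodesic starts at the identity. The word metric $d$ of $X$ is
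bounded above by the path metric of $Y$, and is invariant under a normal
subgroup $W_0$ of finite index in $W$. Put $\|u\|=d(1,u)$. Then
$\|u\|\le\ell(u)$ for all $u$, the function $\|\cdot\|$ is subadditive
on $W_0$, and the shortcut provided by $y$ gives
\begin{equation}\label{shortcut}
\|q_0^{\,j}\|<\ell(q_0^{\,j})\qquad\text{for all }j\ge1.
\end{equation}

The map $q\mapsto(qW_0,\ell(q))$ is a homomorphism from $Q$ to the
finite group $W/W_0\times\ZZ/\ell(q_0)$. Let $Q_0$ be the preimage of
the identity. The image of $Q$ is a subgroup, so every element of $Q$
can be carried into $Q_0$ by right multiplication by one of finitely
many elements of $Q$. Together with the extension property and the
divergence of $V(t_r)$, this shows that
\begin{equation}\label{diverge}
\sum_{q\in Q_0}t_r^{\,\ell(q)}=\infty.
\end{equation}

Let $J$ be the set of elements of $Q_0$ that are not products of two
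elements of $Q_0$. By additivity of $\ell$, the set $J$ generates $Q_0$.
We claim that it does so freely. Suppose that
$q_1\cdots q_k=q_1'\cdots q_l'$, with all factors in $J$. By
\ref{junction}, any reduced word for this element splits according to
both factorizations. If $\ell(q_1)<\ell(q_1')$, we obtain $q_1'=q_1u$,
where $u\ne1$ is an initial segment of $q_2\cdots q_k$ and a terminal
segment of $q_1'$. Then $u\in Q$, and hence $u\in Q_0$, which is
impossible since $q_1'\in J$. By symmetry $q_1$ and $q_1'$ have the same
length, so they are equal, and the claim follows by induction. In view
of (\ref{diverge}), we deduce that
$\sum_{q\in J}t_r^{\,\ell(q)}\ge1$.

Let $j\ge1$ be least with $q_0^{\,j}\in Q_0$. If $q_0^{\,j}$ were a
product of two elements of $Q_0$, the first factor would have length
divisible by $\ell(q_0)$, and by \ref{junction} it would be a smaller
positive power of $q_0$. Hence $q_0^{\,j}\in J$, and (\ref{shortcut})
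gives $\sum_{q\in J}t_r^{\,\|q\|}>1$. Some finite partial sum already
exceeds $1$, so there is a positive $t<t_r$ with
$\sum_{q\in J}t^{\|q\|}>1$. By freeness and subadditivity,
$$\sum_{u\in W}t^{\|u\|}\ge
\sum_{k\ge1}\Big(\sum_{q\in J}t^{\|q\|}\Big)^k=\infty.$$
Since $\Gamma$ preserves $d$ and is transitive on the vertices, the left
side is the Poincar\'e series of $X$. Thus
$\omega(X)\ge1/t>\lambda_r$.
\end{proof}

\section{Proof of the main theorem}\label{final section}

\begin{para}\label{cases}
Any finite generating set $X$ of $\Gamma$ contains a set $X_0$ of $r$
elements whose classes form a basis of $H_1(\Gamma;\FF)$. By Lemma
\ref{free or all}, one of the following holds:
\begin{enumerate}
\item[(i)] the elements of $X_0$ are independent;
\item[(ii)] $X_0$ is a generating set which is not geometric;
\item[(iii)] $X_0$ is a geometric generating set.
\end{enumerate}
\end{para}

\begin{proof}[Proof of Theorem \ref{main}]
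Choose $X_0$ as in \ref{cases}. In case (i), counting reduced words in
$X_0$ gives $\omega(X)\ge2r-1>\lambda_r$.

In case (ii), assume that $\omega(X_0)\le\lambda_r$. Then Proposition
\ref{weighing} applies to $X_0$ for every positive $t<t_r$. Letting $t$
tend to $t_r$, we obtain
$$(2r-1)t_r-1\le\frac{2r\,t_r^{\,r}}{1+2t_r+\cdots+2t_r^{\,r-1}}
<\frac{2r\,t_r^{\,r}}{1+t_r+\cdots+t_r^{\,r-1}},$$
which contradicts (\ref{root}). Hence
$\omega(X)\ge\omega(X_0)>\lambda_r$.

In case (iii), if $X\not\subset X_0\cup X_0^{-1}\cup\{1\}$, then
$\omega(X)>\lambda_r$ by Proposition \ref{extra generator}.

It remains to observe that if
$X\cup X^{-1}\cup\{1\}=X_0\cup X_0^{-1}\cup\{1\}$ for a geometric
generating set $X_0$, then $X$ and $X_0$ define the same word length, so
that $\omega(X)=\lambda_r$ by \ref{tessellation}.
\end{proof}

The argument of \cite[Proposition 5.2]{CS} turns Theorem \ref{main} into
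a sharp bound on displacements.

\begin{corollary}
Suppose that $\Gamma$ acts by isometries on a metric space. Let $P$ be a
point, let $d_P(\gamma)$ denote the distance from $P$ to
$\gamma\cdot P$, and suppose that
$$\delta=\limsup_{\rho\to\infty}\frac1\rho
\log\#\{\gamma\in\Gamma\;|\;d_P(\gamma)\le\rho\}$$
is finite. Then every finite generating set $X$ satisfies
$$\delta\cdot\max_{x\in X}d_P(x)\ge\log\lambda_r.$$
Equality holds for a geometric generating set acting on its Cayley
graph, with $P$ a vertex.
\end{corollary}

\begin{proof}
Set $D=\max_{x\in X}d_P(x)$, which is positive since $\delta$ is finite.
We have $d_P(\gamma)\le D|\gamma|_X$ for every $\gamma$, and hence
$\log\omega(X)\le\delta D$. Now apply Theorem \ref{main}. In the case of
the Cayley graph, $D=1$ and $\delta=\log\lambda_r$.
\end{proof}

For a finite generating set $X$, let $h(X)$ be the infimum of
$|\partial A|/|A|$ over the non-empty finite sets $A\subset\Gamma$,
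where $\partial A$ is the set of edges of the Cayley graph that have
exactly one endpoint in $A$.

\begin{corollary}\label{cheeger}
Every finite generating set $X$ of $\Gamma$ satisfies
$h(X)\ge2\sqrt{r(r-2)}$, and equality holds if $X$ is geometric.
\end{corollary}

\begin{proof}
The edge-isoperimetric constant of the regular tessellation by $p$-gons
with $q$ at each vertex is $(q-2)\sqrt{1-4/((p-2)(q-2))}$
\cite{HJL,HS}. For $p=q=2r$ this equals $2\sqrt{r(r-2)}$, which proves
the second assertion and disposes of case (iii) of \ref{cases}.

In the other two cases, let $A$ be a non-empty finite set, and let $e$
be the number of $X_0$-edges with both endpoints in $A$. These edges
carry at least $e-|A|$ linearly independent cycles. Hence
$e\ge(2r-1)(e-|A|)$; in case (i) this holds because there are no cycles,
and in case (ii) it follows from Proposition \ref{isoperimetric}. Thus
$$|\partial A|\ge2r|A|-2e\ge\Big(2r-2-\frac1{r-1}\Big)|A|.$$
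The square of the coefficient on the right is $4r(r-2)+(r-1)^{-2}$, and
the first assertion follows.
\end{proof}

\end{document}
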